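\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[left=3.18cm,right=3.18cm,top=2.54cm,bottom=2.54cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}

\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\gEnd}{\underline{End}}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gHom}{\underline{Hom}}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tZ}{\widetilde{Z}}

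\begin{document}

\setcounter{tocdepth}{1}

\title[Artin's Conjecture over Finite Fields]{Commonly Graded Algebras of Dimension Three and Artin's Conjecture over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be the algebraic closure of a finite field. We prove that a noetherian commonly graded $k$-algebra of Gelfand-Kirillov dimension at most three satisfies a polynomial identity if and only if the Hilbert series of its finitely generated graded modules are rational with a common denominator. Hence, over $k$, Artin's conjecture on the birational classification of noncommutative projective surfaces holds for every surface whose modules have Hilbert polynomials: the function division ring is finite over its center. The surface is not assumed to be smooth, to have a dualizing complex, or to contain a point. In particular, in Gelfand-Kirillov dimension at most three, noetherian commonly graded AS-regular $k$-algebras and $k$-algebras with a noncommutative resolution satisfy polynomial identities.
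\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A $\mathbb{Z}$-graded algebra is called commonly graded if it is locally finite and bounded-below. Such algebras appear as noncommutative resolutions of Artin-Schelter Gorenstein (AS-Gorenstein for short) singularities, and their homological theory was developed by Li and Wu \cite{LW}. In Gelfand-Kirillov dimension (GK-dimension for short) three, the singularities and their resolutions are coordinate rings of noncommutative projective surfaces. The central open problem about these surfaces is their birational classification.

Let $A$ be a noetherian connected graded domain of GK-dimension three. Its graded quotient ring is a skew Laurent ring $D[w^{\pm1};\sigma]$, and $D$ is called the function division ring of $A$. Artin \cite{Ar} conjectured that, for well-behaved $A$, the ring $D$ is finite over its center, or comes from a noncommutative ruled surface, or comes from a Sklyanin algebra; see \cite{SV} for a survey. The last two families are built from automorphisms and derivations of curves. Over $k=\overline{\mathbb{F}}_p$ every automorphism of a curve has finite order, and all members of these families are finite over their centers. So over $k$ the conjecture says exactly that $D$ is finite over its center.

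The analogous statement in GK-dimension two follows from the classification of Artin and Stafford \cite{AS}. In GK-dimension three it is known for connected AS-regular algebras generated in degree one, by Artin, Tate and Van den Bergh \cite{ATV}. The closest general result is due to Bell \cite{Be}: in positive characteristic, a filtered deformation of a finitely generated commutative domain of Krull dimension two satisfies a polynomial identity (is PI, for short). See \cite{BL} for related work in three variables, and \cite{CN} for a recent search for counterexamples to Artin's conjecture. All these results on surfaces start from a commutative curve lying on the surface. The main obstacle in general is that no such curve is given. A priori there need not be even one module of GK-dimension one.

Our only assumption concerns Hilbert series. A noetherian commonly graded algebra is called \emph{uniformly rational} if the Hilbert series of its finitely generated graded left and right modules are rational functions with a common denominator. For instance, this holds if these modules have Hilbert polynomials.

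\begin{theorem}[Theorem \ref{main}]
Let $A$ be a noetherian commonly graded algebra over $\overline{\mathbb{F}}_p$ with $\GK A\leqslant 3$. Then $A$ is PI if and only if $A$ is uniformly rational.
\end{theorem}

This gives Artin's conjecture over $\overline{\mathbb{F}}_p$ for uniformly rational algebras.

\begin{theorem}[Theorem \ref{Artin}]
Let $A$ be a uniformly rational noetherian connected graded domain of GK-dimension three over $\overline{\mathbb{F}}_p$. Then the function division ring of $A$ is finite-dimensional over its center, which is a field of transcendence degree two.
\end{theorem}

For the algebras that motivated \cite{LW}, the assumption on Hilbert series holds automatically.

\begin{theorem}[Corollary \ref{regular}]
Let $A$ be a noetherian commonly graded algebra over $\overline{\mathbb{F}}_p$ with $\GK A\leqslant3$. Then $A$ is PI in each of the following cases.
\begin{itemize}
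\item[(1)] $A$ is AS-regular or, more generally, a factor of a noetherian commonly graded algebra of finite global dimension.
\item[(2)] $A$ has a noncommutative resolution, in the sense that $\gEnd_A(M)$ is noetherian of finite global dimension for some finitely generated graded generator $M$.
\end{itemize}
\end{theorem}

The first theorem fails over every field that is not algebraic over a finite field, and it fails over $\overline{\mathbb{F}}_p$ in GK-dimension five (Example \ref{sharp}). We do not settle Artin's conjecture over other fields. Nor do we decide whether every noetherian graded algebra of GK-dimension three over $\overline{\mathbb{F}}_p$ is uniformly rational.

The main step is to show that every module of GK-dimension two has a nonzero annihilator (Theorem \ref{no exotic} and Corollary \ref{bounded}). Over a finite field, the graded left ideals whose quotients satisfy a given growth bound form a compact space. By the noetherian property, each of them contains one of finitely many such ideals. To exploit this we need many elements that generate slowly growing submodules of a critical module $Z$ of GK-dimension two. We take a linear form on $(Z/sZ)_n$, for a suitable $s\in A$, and pass to the lowest degree of the largest submodule of $Z$ on which the form vanishes. As $n$ grows, this forces $Z$ to have a non-scalar endomorphism modulo modules of GK-dimension at most one. It follows that the surface contains infinitely many commutative curves. A generic hyperplane section meets all of them, and this yields the polynomial identity.

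The compactness argument is an elementary counterpart of the Hilbert schemes of Artin and Zhang \cite{AZ2}. Our use of multiplicities and critical modules follows \cite{ATV}. Deducing a polynomial identity from an extra endomorphism is in the spirit of the centralizer arguments in \cite{Be}.

Section \ref{Preliminaries} contains preliminaries and a reduction to prime connected graded algebras. In Section \ref{Points and Curves} we study critical modules of GK-dimension one and two. The main step is carried out in Section \ref{Exotic}. In Section \ref{Identities} we prove the first theorem, and in Section \ref{Applications} we derive the other two.

\section{Preliminaries}\label{Preliminaries}

\subsection{Notations and Conventions}
Let $k$ be the algebraic closure of a finite field. Algebras are over $k$ unless another field is named. For a field extension $F/k$, write $A_F=A\otimes_kF$. Noetherian means left and right noetherian, and $A^o$ is the opposite ring of $A$.

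Modules are left modules. Modules and ideals are graded, and their elements are taken to be homogeneous. The category of finitely generated graded $A$-modules is denoted by $\gr A$, and its quotient by the finite-dimensional modules by $\qgr A$. We write $M(n)_i=M_{n+i}$, use $\Hom$ for maps of degree zero, and put $\gHom(M,N)=\bigoplus_n\Hom(M,N(n))$. For a graded vector space $M$, let
$$h_M(n)=\dim M_n\quad\text{and}\quad H_M(t)=\sum_nh_M(n)t^n.$$
A \emph{prime} of a connected graded algebra $A$ means a graded prime ideal other than $A_{\geqslant1}$.

We use the following known results. The first three hold over any field.
\begin{itemize}
\item[(F1)] \cite{GS,NO} Let $A$ be an infinite-dimensional prime noetherian connected graded algebra. Every essential graded one-sided ideal, and so every nonzero graded ideal, contains a homogeneous regular element. Inverting the homogeneous regular elements gives the graded quotient ring $Q$, which is a graded matrix ring over a graded division ring.
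\item[(F2)] \cite[Chapter 13]{MR} A noetherian ring is PI if its minimal prime factors are. The endomorphism ring of a finitely generated module over a PI ring is PI; hence so is any ring that is a finitely generated module over a PI subring. Every nonzero ideal of a prime PI ring contains a nonzero central element.
\item[(F3)] \cite{SW} A finitely generated prime algebra of GK-dimension one is PI.
\item[(F4)] (de Jong \cite[Theorem 5.1]{ASZ}) A noetherian locally finite graded algebra over an algebraically closed field remains noetherian after any field extension.
\item[(F5)] \cite[Sections 4 and 5]{AZ1} A noetherian connected graded PI algebra $C$ satisfies the condition $\chi_1$. In particular, $\varinjlim_m\gHom_{C^o}(C_{\geqslant m},C)$ is finite-dimensional in each degree.
\end{itemize}

\subsection{Hilbert Polynomials}

\begin{definition}
Let $A$ be a noetherian commonly graded algebra over a field.
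\begin{itemize}
\item[(1)] $A$ is uniformly rational if there is $0\neq q(t)\in\mathbb{Z}[t]$ such that $q(t)H_M(t)\in\mathbb{Z}[t^{\pm1}]$ for every $M$ in $\gr A$ or $\gr A^o$.
\item[(2)] $A$ has Hilbert polynomials if, for every such $M$, the function $h_M(n)$ agrees with a polynomial for $n\gg0$.
\end{itemize}
\end{definition}

Both properties pass to factor algebras, and (2) implies (1).

\begin{lemma}\label{necessary}
Every noetherian commonly graded PI algebra $A$ is uniformly rational.
\end{lemma}
\begin{proof}
We may assume that $A$ is infinite-dimensional and, by noetherian induction, that its proper factors are uniformly rational. If $IJ=0$ for nonzero ideals $I$ and $J$, then every module is an extension of modules over $A/I$ and $A/J$, and we are done. So let $A$ be prime. For $m\gg0$, the nonzero ideal $AA_{\geqslant m}A$ lies in $A_{\geqslant1}$. By (F2) it contains a central element $c\neq0$ of degree $g>0$. If $M'$ is the kernel of $c$ on $M$, then $(1-t^g)H_M=H_{M/cM}-t^gH_{M'}$. Both $M/cM$ and $M'$ are modules over $A/cA$.
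\end{proof}

\begin{lemma}\label{base change}
Let $A$ be a noetherian connected graded $k$-algebra with Hilbert polynomials, and let $F/k$ be a field extension. Then $A_F$ is noetherian with Hilbert polynomials. If $A$ is prime, so is $A_F$.
\end{lemma}
\begin{proof}
By (F4), $A_F$ is noetherian. So each finitely generated module is defined over a finitely generated extension of $k$. Having Hilbert polynomials passes to finite field extensions, by restriction of scalars. It remains to pass from a field $E$ to $E(x)$. Given $M\in\gr A_{E(x)}$, let $M'$ be the $A_E[x]$-submodule generated by a finite generating set of $M$. Each $M'_n$ is a free $E[x]$-module of rank $h_M(n)$. Hence $h_M=h_{M'/xM'}$, and $M'/xM'\in\gr A_E$.

If $aA_Fb=0$ with $a,b\neq0$, the Nullstellensatz gives a specialization of their coefficients to $k$ under which $a$ and $b$ remain nonzero. Then $A$ is not prime.
\end{proof}

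In the rest of this subsection, $A$ is a noetherian connected graded algebra with Hilbert polynomials over an infinite field. If $M\in\gr A$ has GK-dimension $d\geqslant1$, then its Hilbert polynomial has leading term $e(M)n^{d-1}/(d-1)!$, where $e(M)$ is a positive integer. We call $M$ \emph{small} if $\GK M\leqslant1$, that is, if $h_M$ is bounded.

A nonzero $M\in\gr A$ is \emph{critical} if it is simple or all its proper quotients have smaller GK-dimension. Critical modules of GK-dimension one and two are called \emph{points} and \emph{curves}, respectively. Every nonzero $M\in\gr A$ has a critical quotient of the same GK-dimension. It also has a critical submodule, as one sees by minimizing first the GK-dimension and then $e$. Inside that submodule, choose a nonzero cyclic submodule with maximal annihilator. Repeating this, we get a finite filtration of $M$ in which each factor is cyclic, is critical, and has the same annihilator as all its nonzero submodules. We call such a filtration a \emph{critical series}.

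If $A$ is prime and infinite-dimensional, then (F1) shows that $\GK M<\GK A$ if and only if $M$ is torsion, meaning that each element is killed by a regular element. Hence, for any prime $\fp$ and any $s\in A$,
\begin{equation}\label{regularity}
s\text{ is regular modulo }\fp\iff\GK A/(\fp+As)<\GK A/\fp.
\end{equation}

\begin{lemma}\label{avoidance}
Given primes $\fp_1,\dots,\fp_r$, some element of positive degree is regular modulo each of them.
\end{lemma}
\begin{proof}
We use induction on $r$. Assume that the primes are distinct and that $\fp_r$ is minimal among them. Let $s$ be regular modulo $\fp_1,\dots,\fp_{r-1}$. By (F1), some $c\in A_{\geqslant1}\cap\fp_1\cap\dots\cap\fp_{r-1}$ is regular modulo $\fp_r$. After taking powers, $\deg s=\deg c$. The degree zero part of the graded quotient ring of $A/\fp_r$ is artinian. So $c^{-1}s+\lambda$ is a unit there for all but finitely many scalars $\lambda$, and we take $s+\lambda c$.
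\end{proof}

\begin{lemma}\label{annihilator}
Let $M$ be a point or a curve. Suppose that every proper quotient of $M$ is killed by an ideal $\fb$ with $\GK A/\fb<\GK M$. (This is automatic for a point.)
\begin{itemize}
\item[(1)] The ideal $\fp=\ann M$ is prime, and it is the annihilator of every nonzero submodule of $M$.
\item[(2)] If $\GK A/\fp=\GK M$, then every element regular modulo $\fp$ acts injectively on $M$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Choose a nonzero submodule $M'$ with maximal annihilator $\fp'$. Then $\fp'$ is prime. Let $\fb$ kill $M/M'$ as in the hypothesis, so that $\fp'\fb M=0$. Then $\fp'M$ is a quotient of a finite sum of shifts of $\fp'/\fp'\fb$. The latter is a finitely generated right $A/\fb$-module. Comparing Hilbert functions gives $\GK\fp'M<\GK M$. Since $M$ is critical, $\fp'M=0$, and (1) follows from the maximality of $\fp'$.

(2) If $sx=0$, then $Ax$ is a quotient of a shift of $A/(\fp+As)$. By \eqref{regularity}, $x=0$.
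\end{proof}

For a small module $W$, let $\Supp W$ be the set of annihilators of the points that are subquotients of $W$. By Lemma \ref{annihilator}, this set is finite, and the support of an extension is the union of the supports of its two terms.

\subsection{A Reduction}

\begin{definition}
An algebra is called standard if it is a prime noetherian connected graded $k$-algebra with Hilbert polynomials, and its graded quotient ring is $Q=Q_0[w^{\pm1};\sigma]$ with $Q_0$ simple artinian and $\deg w=1$.
\end{definition}

\begin{lemma}\label{reduction}
Suppose that all standard algebras of GK-dimension at most $d$ are PI. Then every uniformly rational noetherian commonly graded algebra $A$ with $\GK A\leqslant d$ is PI.
\end{lemma}
\begin{proof}
The subalgebra $B=k\oplus A_{\geqslant1}$ contains the ideal $I=AA_{\geqslant m}A$ of finite codimension, for $m\gg0$. Let $J$ be a left ideal of $B$, and choose $x_1,\dots,x_r\in J$ generating $AJ$. Then
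$$IJ\subseteq\sum Bx_i\subseteq J\subseteq AJ,$$
and $AJ/IJ$ is finite-dimensional. The same holds on the right. So $B$ is noetherian and uniformly rational. By (F2) we may replace $A$ by $B$, and then by an infinite-dimensional prime factor of $B$.

The poles in $\mathbb{C}^\times$ of a rational series with integer coefficients of polynomial growth are roots of unity. So there is $\ell>0$ such that $h_M(\ell n)$ is eventually polynomial for all $M$ in $\gr A$ or $\gr A^o$. By (F1), $Q$ is a graded matrix ring over some $D[u^{\pm1};\tau]$ with $\deg u>0$. Take $\ell$ divisible by $\deg u$, and let $A^{(\ell)}=\bigoplus_nA_{\ell n}$.

An $A^{(\ell)}$-submodule $N$ of $\bigoplus_nA_{\ell n+i}$ is recovered from the left ideal $AN$, and similarly on the right. Hence $A^{(\ell)}$ is noetherian and $A$ is a finitely generated $A^{(\ell)}$-module. Every $N\in\gr A^{(\ell)}$ equals $(A\otimes_{A^{(\ell)}}N)^{(\ell)}$, so $A^{(\ell)}$ has Hilbert polynomials. Its graded quotient ring $Q^{(\ell)}$ is a finite product of rings $M_r(D)[w^{\pm1};\sigma]$ with $\deg w=1$. The images of $A^{(\ell)}$ in the factors are orders in them, and so are standard. Thus $A^{(\ell)}$ is PI, and so is $A$.
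\end{proof}

\section{Points and Curves}\label{Points and Curves}

In this section we divide curves into two classes according to their endomorphisms. Over $k$, we show that a curve with a non-scalar endomorphism is a module over a factor algebra of GK-dimension two. Throughout, $A$ is a noetherian connected graded algebra with Hilbert polynomials.

\subsection{Endomorphisms of Curves}
In this subsection the ground field is any algebraically closed field $\Omega$.

In the quotient of $\gr A$ by the small modules, a module of GK-dimension at most two has finite length, and the curves represent the simple objects of GK-dimension two. For a curve $Z$, let $\tZ$ be the submodule of the graded injective hull of $Z$ spanned by the elements $x$ with $(Ax+Z)/Z$ small. The morphisms from $M$ to $Z$ in the quotient category are then given by $\Hom(M,\tZ)$.

A nonzero finitely generated submodule of $\tZ$ is called a \emph{lattice}. Every lattice $L$ is a curve with $\widetilde L=\tZ$, and any two lattices have nonzero intersection. A map from a lattice to $\tZ$ extends uniquely to $\tZ$. The ring $\gEnd_A(\tZ)$ is a graded division ring, which we let act on the right. Its degree zero part is denoted by $K(Z)$.

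\begin{definition}
A curve $Z$ is called exotic if $K(Z)=\Omega$.
\end{definition}

\begin{lemma}\label{curves}
Let $Z$ be a curve.
\begin{itemize}
\item[(1)] Let $\GK M\leqslant2$. Then $\dim_{K(Z)}\Hom(M,\tZ(n))$ is bounded independently of $n$. The modules $\tZ(n)$ for which it is nonzero fall into finitely many isomorphism classes.
\item[(2)] If $Z$ is exotic and $\GK A/As\leqslant2$, then $h_{Z/sZ}$ is bounded.
\item[(3)] Let $f\in K(Z)\setminus\Omega$ and $F=\Omega(f)$. For every lattice $L$, the dimensions $\dim_FL_nF$ are bounded.
\end{itemize}
\end{lemma}
\begin{proof}
(1) This holds because $M$ has finite length in the quotient category.

(2) The kernel of $s$ on $Z_n$ is $\Hom(A/As,Z(n))$, which has bounded dimension by (1). Since $h_Z$ is eventually linear, the cokernel also has bounded dimension.

(3) The element $f$ is transcendental over $\Omega$. Let $N$ bound the Hilbert function of $(L+Lf)/L$. Then $\dim_\Omega(L_n+L_nf+\dots+L_nf^i)\leqslant h_L(n)+iN$ for all $i$. So $\dim_FL_nF\leqslant N$.
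\end{proof}

A point $P$ is called \emph{periodic} if some $c\in A$ of positive degree acts on $P$ as a nonzero $A$-linear endomorphism. Such an endomorphism is injective, so nonzero submodules of $P$ are periodic too.

\begin{lemma}\label{few points}
Let $A$ be prime of GK-dimension three, and let $Z$ be a cyclic exotic curve. Then the periodic points $P$ with $\gHom(Z,P)\neq0$ have only finitely many different annihilators.
\end{lemma}
\begin{proof}
We may assume that $Z=Az$ with $\deg z=0$. Choose a regular element $s$, of degree $g$, with $sz=0$. Let $P_1,\dots,P_N$ be periodic points with distinct annihilators, each receiving a nonzero map from $Z$. After shifting and passing to images, each $P_i$ is a quotient of $Z$; let $z_i$ be the image of $z$. By Lemma \ref{annihilator}, the $P_i$ are pairwise non-isomorphic simple objects of $\qgr A$. So $Z\to\bigoplus P_i$ is surjective in large degrees.

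Let $c_i$ act on $P_i$ as in the definition, and let $n$ be a large common multiple of the degrees of the $c_i$. A power of $c_i$ sends $z_i$ to a nonzero element of $(P_i)_n$ killed by $s$. As $h_{P_i}$ is eventually constant, $s:(P_i)_n\to(P_i)_{n+g}$ is not surjective. Hence $N\leqslant h_{Z/sZ}(n+g)$, which is bounded by Lemma \ref{curves} (2).
\end{proof}

\subsection{Compactness over a Finite Field}
We return to the ground field $k$. Since $A$ is finitely presented, $A=A'\otimes_{k_0}k$ for a finite field $k_0$ and a noetherian $k_0$-algebra $A'$. Any finite collection of finitely generated modules and maps descends to a finite field. We fix such forms and enlarge $k_0$ when needed. Elements, submodules and linear forms defined over $k_0$ are called \emph{$k_0$-rational}. A submodule of a finitely generated module defined over $k_0$ has finitely many Galois conjugates, and their intersection is $k_0$-rational.

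\begin{lemma}\label{compact}
For any function $b:\mathbb{N}\to\mathbb{N}$, let $X_b$ be the set of $k_0$-rational left ideals $J$ with $h_{A/J}\leqslant b$. Then there are $J_1,\dots,J_r\in X_b$ such that each member of $X_b$ contains some $J_i$.
\end{lemma}
\begin{proof}
The subspaces of $A'_j$ form a finite set. Their product over all $j$ is a compact space, in which $X_b$ is closed. Each $J\in X_b$ is finitely generated, so $\{J'\in X_b\mid J'\supseteq J\}$ is open. Finitely many of these sets cover $X_b$.
\end{proof}

\begin{corollary}\label{small}
\begin{itemize}
\item[(1)] If $W$ is small, then so is $A/\ann W$. Hence Lemma \ref{annihilator} applies to every curve.
\item[(2)] Every point is periodic.
\item[(3)] Let $W$ be small, and let $s$ be regular modulo each member of $\Supp W$. Then $s:W_n\to W_{n+\deg s}$ is bijective for $n\gg0$.
\end{itemize}
\end{corollary}
\begin{proof}
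(1) Apply Lemma \ref{compact} with $b$ a constant bounding $h_W$. Every $k_0$-rational element of $W$ is killed by some $J_i$. These elements span $W$, so $\ann W\supseteq\bigcap J_i$.

(2) If $P$ is a point, then $A/\ann P$ is prime of GK-dimension one. By (F2) and (F3), it has a nonzero central element of positive degree.

(3) By (1) and Lemma \ref{annihilator} (2), $s$ is injective on every point in a critical series of $W$. So it is injective on $W$ in large degrees, where $h_W$ is constant.
\end{proof}

\begin{proposition}\label{non-exotic}
If a curve $Z$ is not exotic, then $\GK A/\ann Z=2$.
\end{proposition}
\begin{proof}
Fix $f\in K(Z)\setminus k$. We first show that $\tZ$ has an automorphism of positive degree. Consider the submodules
$$Z^{[a]}=\{z\in Z\mid zf,\dots,zf^a\in Z\}\qquad(a\geqslant0).$$
Choose $k_0$ over which the inclusion $Z\to Z+Zf$ and the map $f:Z\to Z+Zf$ are defined. Then every $Z^{[a]}$ is $k_0$-rational. The map $z\mapsto zf^{a+1}$ embeds $Z^{[a]}/Z^{[a+1]}$ in $(Z+Zf)/Z$, whose Hilbert function is bounded by some $N$.

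For $n\gg0$, let $\alpha(n)$ be the largest $a$ with $Z^{[a]}_n\neq0$. Since $f$ is transcendental, $\alpha(n)<h_Z(n)$. Put $C=e(Z)+1$. Then $\alpha(n)-Cn\to-\infty$, so infinitely many $n$ satisfy
$$\alpha(n+j)\leqslant\alpha(n)+Cj\quad\text{for all }j\geqslant0.$$
For each such $n$, choose a nonzero $k_0$-rational $z_n\in Z^{[\alpha(n)]}_n$. Then
$$\dim A_jz_n\leqslant\dim Z^{[\alpha(n)]}_{n+j}\leqslant N(Cj+1).$$
By Lemma \ref{compact}, one left ideal $J$ with $\GK A/J\leqslant2$ kills infinitely many $z_n$. By Lemma \ref{curves} (1), $\tZ(n)\cong\tZ(n')$ for some $n\neq n'$. Thus $\tZ$ has an automorphism $u$ of degree $\delta>0$.

Let $F=k(f)$. For every lattice $L$, the $A_F$-module $LF$ is finitely generated. By Lemmas \ref{base change} and \ref{curves} (3), $\dim_FL_nF$ is eventually constant. Choose $L$ so that this constant is minimal. Then there is $n_0$ such that
$$L_n\subseteq(L\cap Lu)_nF\subseteq L_{n-\delta}uF\quad\text{for all }n\geqslant n_0.$$
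By induction on $n$, an element of $A$ that kills the finite-dimensional space $L_{<n_0}$ kills $L$. So $A/\ann L$ embeds in a finite sum of shifts of $L$. Finally, $\ann Z=\ann(Z\cap L)=\ann L$ by Lemma \ref{annihilator}.
\end{proof}

\section{Nonexistence of Exotic Curves}\label{Exotic}

In this section $A$ is a prime noetherian connected graded $k$-algebra with Hilbert polynomials, of GK-dimension two or three. We first construct a linear system without base points. We then use it to rule out exotic curves.

\begin{lemma}\label{base points}
There are elements $s_0,s_1,s_2$ of the same degree $\ell>0$ such that $s_0$ is regular in $A$ and, modulo each prime of $A$, at least one of the three is regular.
\end{lemma}
\begin{proof}
Choose a regular $s_0$ of positive degree, and let $Z_1,\dots,Z_r$ be the factors of a critical series of $A/As_0$. If $Z_i$ is faithful, then $\GK A=3$ and $Z_i$ is an exotic curve, by Corollary \ref{small} and Proposition \ref{non-exotic}. Let $S$ consist of
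\begin{itemize}
\item the annihilators of the infinite-dimensional unfaithful $Z_i$, and
\item the annihilators of the points that receive a nonzero map from a faithful $Z_i$.
\end{itemize}
By Lemma \ref{few points} and Corollary \ref{small} (2), $S$ is a finite set of nonzero primes. By Lemma \ref{avoidance}, choose $s_1$ regular modulo each member of $S$. The modules $A/(\fq+As_1)$ with $\fq\in S$ are small. Let $S'$ be the union of their supports, and choose $s_2$ regular modulo each member of $S'$.

Suppose that neither $s_0$ nor $s_1$ is regular modulo a prime $\fp$. Then $\fp\neq0$ and $\fp\notin S$. By \eqref{regularity}, $A/(\fp+As_0)$ has a critical quotient $M$ with $\GK M=\GK A/\fp$, and then $\ann M=\fp$. Some $Z_i$ has a nonzero map to $M$, so $\fq=\ann Z_i$ is contained in $\fp$.

The factor $Z_i$ is not faithful. Indeed, if it were, then $M$ could not be a point because $\fp\notin S$. Nor could $M$ be a curve, since the map would then be injective and $\fp$ would kill $Z_i$. Thus $\fq\in S$, and $A/(\fp+As_1)$ is a quotient of the small module $A/(\fq+As_1)$. By \eqref{regularity}, $\GK A/\fp=1$, and $A/(\fp+As_1)$ has a point quotient with annihilator $\fp$. Hence $\fp\in S'$ and $s_2$ is regular modulo $\fp$. Finally, replace the $s_i$ by powers of equal degree.
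\end{proof}

We fix $s_0,s_1,s_2$ and $\ell$ from now on.

\begin{corollary}\label{monotone}
If $W$ is small and has no nonzero finite-dimensional submodule, then $h_W(m)\leqslant h_W(m+\ell)$ for all $m\in\mathbb{Z}$.
\end{corollary}
\begin{proof}
If $W\neq0$, choose a submodule $P$ that is maximal among those which are points. Then $W/P$ has no nonzero finite-dimensional submodule. So $W$ has a finite filtration whose factors are points. On each factor some $s_i$ acts injectively, by Lemma \ref{annihilator} (2) and Corollary \ref{small} (1).
\end{proof}

For a positive integer $C$, a submodule $L$ of a curve is called \emph{$C$-slow} if
$$h_L(m+\ell)\leqslant h_L(m)+C\quad\text{for all }m\in\mathbb{Z}.$$
If $L\neq0$ is $C$-slow and $d$ is its lowest degree, then
\begin{equation}\label{slow}
h_L(d+j)\leqslant C(j+1)\quad\text{for all }j\geqslant0.
\end{equation}

\begin{lemma}\label{lowest}
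Let $Z$ be an exotic curve. After replacing $Z$ by a lattice in $\tZ$, there is an injective endomorphism $u$ of $Z$, of degree $\delta\geqslant0$, with the following property. For every finite field of definition $k_0$ and every $C$, there is a finite set $T$ of nonzero elements of $Z$ such that each nonzero $k_0$-rational $C$-slow submodule of $Z$ contains, in its lowest degree, an element $yu^i$ with $y\in T$ and $i\geqslant0$.
\end{lemma}
\begin{proof}
Let $Y(k_0,C)$ be the set of nonzero $k_0$-rational $z\in Z$ with $\dim A_jz\leqslant C(j+1)$ for all $j\geqslant0$. By \eqref{slow}, it suffices to arrange that every element of $Y(k_0,C)$ is a scalar multiple of some $yu^i$.

We claim that the elements of $Y(k_0,C)$ have only finitely many different annihilators. By Lemma \ref{compact}, it is enough to consider those killed by a fixed $k_0$-rational left ideal $J$ with $\GK A/J\leqslant2$. Let $M'$ and $Z'$ be the $k_0$-forms of $A/J$ and $Z$, and work in $\gr A'$ modulo small modules. Morphism spaces in this quotient category commute with extension of scalars to $k$, because every submodule with small quotient contains a $k_0$-rational one. So, by Lemma \ref{curves} (1) and the equality $K(Z)=k$, there are only finitely many morphisms from $M'$ to each simple object $Z'(n)$. The object $M'$ has finite length, so it has finitely many simple quotients up to isomorphism. Hence the nonzero morphisms $M'\to Z'(n)$, for all $n$ together, have finitely many kernels. Since $Z$ has no nonzero small submodule, the annihilator of $z$ is determined by the corresponding kernel in the quotient category. This proves the claim. The same argument applies to any lattice in place of $Z$.

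If all the sets $Y(k_0,C)$ are finite, take $u=1$ and $T=Y(k_0,C)$.

Otherwise one of them is infinite. It is finite in each degree, so it contains elements of infinitely many degrees with the same annihilator. Two nonzero elements of $\tZ$ with the same annihilator differ by a homogeneous automorphism of $\tZ$. As $K(Z)=k$, it follows that $\gEnd_A(\tZ)=k[u^{\pm1}]$ with $\deg u>0$. Moreover, there is $0\neq x\in Z$ with $xu^i\in Z$ for infinitely many $i\geqslant0$. Since $Z$ is noetherian, $xu^m\in\sum_{0\leqslant i<m}Axu^i$ for some $m>0$. Replace $Z$ by the lattice $\sum_{0\leqslant i<m}Axu^i$, so that $Zu\subseteq Z$. For this new $Z$, form $T$ by choosing an element of least degree for each annihilator that occurs in $Y(k_0,C)$.
\end{proof}

For $Z$ and $u$ as in Lemma \ref{lowest} and $0\neq y\in Z$, the chain $Z\supseteq Zu\supseteq\dots\supseteq Zu^i\supseteq Ayu^i$ shows that $Z/Ayu^i$ has a filtration with factors
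\begin{equation}\label{factors}
(Z/Zu)(-a\delta)\quad(0\leqslant a<i)\qquad\text{and}\qquad(Z/Ay)(-i\delta).
\end{equation}
Since $h_Z$ is eventually linear, we may also fix $C_0$ such that $Z$ is $C_0$-slow.

\begin{lemma}\label{finite support}
Let $Z$ be as in Lemma \ref{lowest}. Then the union $\Sigma$ of the sets $\Supp(Z/L)$, over all nonzero submodules $L$ of $Z$, is finite.
\end{lemma}
\begin{proof}
Fix a finite field of definition $k_0$, and let $T$ be the set attached to $k_0$ and $C_0$. Let $L\neq0$. Replacing $L$ by the intersection of its Galois conjugates can only enlarge $\Supp(Z/L)$. So we may assume that $L$ is $k_0$-rational. Next replace $L$ by the preimage of the largest finite-dimensional submodule of $Z/L$. This preserves both rationality and the support.

By Corollary \ref{monotone}, $h_{Z/L}(m)\leqslant h_{Z/L}(m+\ell)$ for all $m$. Hence $L$ is $C_0$-slow, and it contains some $yu^i$ with $y\in T$. By \eqref{factors},
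\[
\Supp(Z/L)\subseteq\Supp(Z/Zu)\cup\bigcup_{y\in T}\Supp(Z/Ay).\qedhere
\]
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{no exotic}
If $\GK A=3$, then $A$ has no exotic curve.
\end{theorem}
\begin{proof}
Suppose that there is one. Take $Z$, $u$, $\delta$, $C_0$ and $\Sigma$ as above, and fix a critical series of $A/As_0$. By Lemma \ref{avoidance}, there is an element $s$ of degree $g>0$ that is regular in $A$, modulo each member of $\Sigma$, and modulo the annihilator of each curve in the series.

For every factor $Y$ of the series, $h_{Y/sY}$ is bounded. This is clear if $Y$ is small, and it is Lemma \ref{curves} (2) if $Y$ is exotic. In the remaining case $s$ acts injectively on $Y$, by Proposition \ref{non-exotic} and Lemma \ref{annihilator} (2), and $h_Y$ is eventually linear. Therefore there is $C_1$ such that
\begin{equation}\label{intersection}
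\dim\bigl(A/(sA+As_0)\bigr)_j\leqslant C_1\quad\text{for all }j.
\end{equation}
Enlarge $k_0$ so that $s$ is $k_0$-rational. Put $C=C_0+C_1$, and let $T$ be the set attached to $k_0$ and $C$ by Lemma \ref{lowest}. The modules $Z/Zu$ and $Z/Ay$, for $y\in T$, have support in $\Sigma$. By Corollary \ref{small} (3), there is $b$ such that each such module $W$ satisfies
\begin{equation}\label{surjective}
W_m=sW_{m-g}\quad\text{for all }m\geqslant b.
\end{equation}
None of these choices depends on the integer $n$ introduced next.

For $n\gg0$ we have $h_Z(n)>h_Z(n-g)$. So there is a nonzero $k_0$-rational linear form $\varphi$ on $Z_n$ that vanishes on $sZ_{n-g}$. Extend $\varphi$ by zero in the other degrees, and put
$$L=\{z\in Z\mid\varphi(Az)=0\},\qquad I=\{a\in A\mid\varphi(aZ)=0\}.$$
Then $L$ is a $k_0$-rational submodule containing $Z_{>n}$, and $I$ is a right ideal containing $s$. The pairing $A_{n-m}\times Z_m\to k$, $(a,z)\mapsto\varphi(az)$, has kernels $I_{n-m}$ and $L_m$. Hence
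$$h_L(m)=h_Z(m)-h_{A/I}(n-m)\quad\text{for all }m\in\mathbb{Z}.$$
The cokernel of right multiplication by $s_0$ on $A/I$ is a quotient of $A/(sA+As_0)$. So \eqref{intersection} gives $h_{A/I}(j+\ell)\leqslant h_{A/I}(j)+C_1$ for all $j\in\mathbb{Z}$. It follows that $L$ is $C$-slow.

Let $d$ be the lowest degree of $L$. By Lemma \ref{lowest}, $L_d$ contains an element $yu^i$ with $y\in T$, so $d=\deg y+i\delta$. By \eqref{slow},
$$h_Z(n+1)=h_L(n+1)\leqslant C(n+2-d).$$
The left side tends to infinity with $n$, and $T$ is finite. Thus $n-i\delta\geqslant b$ once $n$ is large enough. For such $n$, \eqref{factors} and \eqref{surjective} give
$$Z_n=sZ_{n-g}+(Ayu^i)_n.$$
But $\varphi$ vanishes on both summands, which contradicts $\varphi\neq0$.
\end{proof}

\begin{corollary}\label{bounded}
Let $\GK A$ be two or three. The following hold, as do their versions for $A^o$.
\begin{itemize}
\item[(1)] $\GK A/\ann M=\GK M$ for every point or curve $M$.
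\item[(2)] Every finitely generated torsion module has nonzero annihilator.
\item[(3)] For every $n\geqslant1$, the left ideal $AA_{\ell n}$ has finite codimension in $A$.
\end{itemize}
\end{corollary}
\begin{proof}
(1) For points, use Corollary \ref{small} (1). For curves there is nothing to prove if $\GK A=2$. If $\GK A=3$, use Theorem \ref{no exotic} and Proposition \ref{non-exotic}.

(2) By (1), the factors of a critical series have nonzero annihilators. Their product is nonzero because $A$ is prime.

(3) The module $A/AA_{\ell n}$ is torsion, since $s_0^n\in A_{\ell n}$. If it is infinite-dimensional, it has a quotient $M$ that is a point or a curve. Some $s_i^n$ is regular modulo $\fp=\ann M$, and $M$ is a quotient of $A/(\fp+As_i^n)$. This contradicts (1) and \eqref{regularity}.
\end{proof}

\section{Polynomial Identities}\label{Identities}

In this section we prove the main theorem. For a standard algebra with graded quotient ring $Q_0[w^{\pm1};\sigma]$, we show first that $Q_0$ is PI, and then that $\sigma$ has finite orbits on the center of $Q_0$.

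\begin{lemma}\label{representation}
Let $A$ be standard and $F/k$ a field extension. Let $V$ be a nonzero graded $A_F$-module such that $\dim_FV_n\leqslant N$ for all $n$. If every regular element of $A$ acts injectively on $V$, then $Q_0$ is PI.
\end{lemma}
\begin{proof}
The space $(Q\otimes_AV)_n$ is the directed union of the $F$-subspaces $c^{-1}V_{n+\deg c}$, with $c$ regular. So its dimension is at most $N$. It is nonzero for some $n$, and then the simple ring $Q_0$ acts on it faithfully by $F$-linear maps.
\end{proof}

\begin{proposition}\label{birational}
Let $A$ be standard of GK-dimension two or three, and suppose that its proper factors are PI. Then $Q_0$ is PI.
\end{proposition}
\begin{proof}
Suppose first that $\GK A=2$, and write $Q_0=M_r(D)$ with $D$ a division ring. As $h_A$ is unbounded, there is $f\in D\setminus k$. The torsion module $(A+Af)/A$ is small. By the proof of Lemma \ref{curves} (3), $V=Ak(f)\subseteq Q$ has bounded dimensions over $k(f)$. So Lemma \ref{representation} applies.

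Now let $\GK A=3$, and let $\mathcal{P}$ be the set of primes $\fp$ with $\GK A/\fp=2$. This set is infinite. Otherwise, choose $c$ of positive degree that is regular in $A$ and modulo every $\fp\in\mathcal{P}$. Then $A/Ac$ has a curve as a quotient. Its annihilator lies in $\mathcal{P}$ by Corollary \ref{bounded} (1), which contradicts \eqref{regularity}.

Let $\Omega$ be an algebraic closure of the rational function field $k(x,y)$, and put
$$s=s_0+xs_1+ys_2\in A_\Omega.$$
By Lemma \ref{base change}, $A_\Omega$ is prime and noetherian with Hilbert polynomials. For every prime $\fq$ of $A$, the element $s$ is regular in $(A/\fq)_\Omega$. Indeed, in each degree the rank of multiplication by $s$ is at least that of multiplication by each $s_i$, and one of the latter maps is injective.

For $\fp\in\mathcal{P}$, the module $A_\Omega/(\fp_\Omega+A_\Omega s)$ therefore has GK-dimension one. Choose a point $P_\fp$ among its quotients. By Lemma \ref{annihilator}, $\fq=A\cap\ann P_\fp$ is a prime of $A$ containing $\fp$. If $\fq\neq\fp$, then $A_\Omega/(\fq_\Omega+A_\Omega s)$ is finite-dimensional and cannot map onto $P_\fp$. Hence
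$$A\cap\ann P_\fp=\fp.$$
The PI algebra $A/\fp$ has a nonzero central element of positive degree. So the points $P_\fp$ are periodic, and they have distinct annihilators.

Each $P_\fp$ receives a nonzero map from some factor of a fixed critical series of $A_\Omega/A_\Omega s$. Thus one factor $Z$ has nonzero maps to infinitely many $P_\fp$. It is not small, since a small module has finite support. So $Z$ is a curve over $A_\Omega$, and it is not exotic by Lemma \ref{few points}. Choose $f\in K(Z)\setminus\Omega$, and put $F=\Omega(f)$ and $V=ZF\subseteq\tZ$. By Lemma \ref{curves} (3), the dimensions $\dim_FV_n$ are bounded.

The ideal $A\cap\ann Z$ lies in infinitely many members of $\mathcal{P}$. If it were nonzero, all of these would be minimal primes over it. So it is zero. Suppose that a regular element $c\in A$ kills some $0\neq z\in V$. The ideal $\ann(A/Ac)$ is nonzero by Corollary \ref{bounded} (2), and it kills the nonzero submodule $Z\cap A_\Omega z$ of $Z$. By the definition of a critical series it kills $Z$, a contradiction. Hence Lemma \ref{representation} applies to $V$.
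\end{proof}

\begin{proposition}\label{finite order}
Under the hypotheses of Proposition \ref{birational}, $A$ is PI.
\end{proposition}
\begin{proof}
By Kaplansky's theorem, $Q_0$ is finite-dimensional over its center $K$. We claim that every $f\in K$ has a finite $\sigma$-orbit.

The module $(A+Af)/A$ is torsion. By Corollary \ref{bounded} (2) and (F1), there is a regular element $c$ of degree $g>0$ with $cAf\subseteq A$. For $a\in A_n$ we have $af=\sigma^n(f)a$. Hence $c\sigma^n(f)A_nA\subseteq A$. Let $U\subseteq K$ be the $k$-span of the elements $\sigma^{\ell n}(f)$ with $n\geqslant1$. By Corollary \ref{bounded} (3) for $A^o$, each $q\in cU$ satisfies $qA_{\geqslant m}\subseteq A$ for $m\gg0$.

Let $\fa=\ann(A/Ac^2)$. This is a nonzero ideal contained in $Ac^2$, so $B=A/\fa$ is PI. Left multiplication by $q$ gives a map of right modules $A_{\geqslant m}\to B$ of degree $g$. It kills $A_{\geqslant m}\fa$, which has finite codimension in $\fa$. We thus obtain a linear map
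$$cU\longrightarrow\varinjlim_m\gHom_{B^o}(B_{\geqslant m},B)_g.$$
If $q\neq0$ lies in its kernel, then $qA_m\subseteq Ac^2$ for $m\gg0$. Since $q$ is a unit of $Q$, this gives $h_A(m)\leqslant h_A(m-g)$ for $m\gg0$. That is impossible, as the Hilbert polynomial of $A$ has positive degree. So the map is injective, and $U$ is finite-dimensional by (F5). Now $\sigma^\ell$ acts on $U$ by an invertible matrix over $k$, which has finite order. The claim follows.

Choose a $K$-basis $b_1=1,\dots,b_r$ of $Q_0$, and finitely many algebra generators $a_\nu w^{n_\nu}$ of $A$ with $a_\nu\in Q_0$. Let $K_1$ be the field generated over $k$ by the $\sigma$-orbits of the coordinates of all $b_ib_j$, $\sigma(b_i)$ and $a_\nu$. By the claim, $\sigma^N$ is trivial on $K_1$ for some $N>0$. The ring $R=\sum K_1b_i$ is a $\sigma$-stable central simple $K_1$-algebra, and $A\subseteq R[w^{\pm1};\sigma]$. By the Skolem-Noether theorem, $\sigma^N$ acts on $R$ as conjugation by a unit $v$. So $R[w^{\pm1};\sigma]$ is a finitely generated module over the commutative subring $K_1[(v^{-1}w^N)^{\pm1}]$. It is PI by (F2), and so is $A$.
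\end{proof}

\begin{theorem}\label{main}
Let $A$ be a noetherian commonly graded $k$-algebra with $\GK A\leqslant3$. Then the following are equivalent.
\begin{itemize}
\item[(1)] $A$ is PI.
\item[(2)] $A$ is uniformly rational.
\end{itemize}
\end{theorem}
\begin{proof}
(1) $\Rightarrow$ (2). This is Lemma \ref{necessary}.

(2) $\Rightarrow$ (1). We prove the implication for $\GK A\leqslant d$, by induction on $d\in\{1,2,3\}$. By Lemma \ref{reduction}, we may assume that $A$ is standard. If $\GK A=1$, apply (F3). Otherwise the proper factors of $A$ are uniformly rational of GK-dimension at most $d-1$, so they are PI. Then $A$ is PI by Proposition \ref{finite order}.
\end{proof}

\section{Noncommutative Surfaces and Noncommutative Resolutions}\label{Applications}

We begin this section with the birational consequence of Theorem \ref{main}. We then give conditions that guarantee uniform rationality.

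\begin{theorem}\label{Artin}
Let $A$ be a uniformly rational noetherian connected graded domain over $k$ with $\GK A=3$. Then its function division ring $D$ is finite-dimensional over its center, which has transcendence degree two over $k$.
\end{theorem}
\begin{proof}
By Theorem \ref{main}, $A$ is PI. So its graded quotient ring $Q$ is PI as well. The center of $Q$ is a graded field containing a nonzero element of positive degree. Hence it equals $K_0[c^{\pm1}]$, with $K_0\subseteq D$ a field and $\deg c>0$. By Posner's theorem, $Q$ has finite rank over its center, so $\dim_{K_0}D<\infty$. The GK-dimension of a finitely generated prime PI algebra is the transcendence degree of the center of its quotient ring \cite[Section 13.10]{MR}. Thus $K_0(c)$ has transcendence degree three, and $K_0$ has transcendence degree two. The center of $D$ is a finite extension of $K_0$.
\end{proof}

\begin{proposition}\label{criteria}
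A noetherian commonly graded algebra $A$ is uniformly rational in each of the following cases.
\begin{itemize}
\item[(1)] $A$ is a factor of $eBe$, where $B$ is a noetherian commonly graded algebra of finite global dimension and $e\in B_0$ is an idempotent.
\item[(2)] The spaces $K_0(\qgr A)\otimes\mathbb{Q}$ and $K_0(\qgr A^o)\otimes\mathbb{Q}$ are finite-dimensional.
\end{itemize}
\end{proposition}
\begin{proof}
(1) As in \cite[Section 3]{LW}, choose primitive idempotents $e_1,\dots,e_r$ such that the $Be_j$ represent the indecomposable finitely generated graded projective modules up to shift. Let $S_j$ be the simple quotient of $Be_j$, and put $\mathbf{H}=(H_{e_iBe_j})$. Finite projective resolutions of the $S_j$ give a matrix $\mathbf{P}$ over $\mathbb{Z}[t^{\pm1}]$ with $\mathbf{HP}=(H_{e_iS_j})$. The right side is diagonal, and its diagonal entries are nonzero Laurent polynomials. So $\det\mathbf{P}$ is nonzero and is a common denominator for the entries of $\mathbf{H}$.

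The right module $eB$ is a finite sum of shifts of the $e_iB$. Hence, for $N\in\gr B$, a finite projective resolution expresses $H_{eN}$ as a $\mathbb{Z}[t^{\pm1}]$-combination of the entries of $\mathbf{H}$. Every $M\in\gr eBe$ has the form $eN$, with $N=Be\otimes_{eBe}M$. Right modules are treated in the same way.

(2) Some nonzero $q(t)\in\mathbb{Z}[t]$, evaluated at the shift $M\mapsto M(-1)$, kills both spaces. Then $q(t)H_M(t)$ is a Laurent polynomial for every $M$.
\end{proof}

\begin{corollary}\label{regular}
Let $A$ be a noetherian commonly graded $k$-algebra with $\GK A\leqslant3$.
\begin{itemize}
\item[(1)] If $A$ is a factor of a noetherian commonly graded algebra of finite global dimension, then $A$ is PI. In particular, this holds if $A$ is AS-regular.
\item[(2)] If $M\in\gr A$ is a generator such that $\gEnd_A(M)$ is noetherian of finite global dimension, then both $A$ and $\gEnd_A(M)$ are PI.
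\end{itemize}
\end{corollary}
\begin{proof}
(1) Apply Proposition \ref{criteria} (1) with $e=1$, and then Theorem \ref{main}.

(2) Let endomorphisms act on the right. Since $M$ is a generator, $B=\gEnd_A(M\oplus A)$ is graded Morita equivalent to $\gEnd_A(M)$. It is commonly graded, and $A\cong eBe$ for the projection $e$ onto $A$. So $A$ is PI by Proposition \ref{criteria} (1) and Theorem \ref{main}. Then $\gEnd_A(M)$ is PI by (F2).
\end{proof}

We close with the examples that limit Theorem \ref{main}.

\begin{example}\label{sharp}
(1) A field that is not algebraic over a finite field contains a nonzero element $q$ that is not a root of unity. The algebra on two generators with relation $yx=qxy$ is noetherian and uniformly rational of GK-dimension two, but it is not PI.

(2) Let $E$ be an elliptic curve over $k$, let $X=E\times E$, and let $\sigma(a,b)=(a+b,b)$. For an ample line bundle $\mathcal{L}$ on $X$, the twisted homogeneous coordinate ring $B(X,\mathcal{L},\sigma)$ is noetherian of GK-dimension five \cite{AV}. It has Hilbert polynomials by the Riemann-Roch theorem, since $\sigma$ acts unipotently on the N\'eron-Severi group. It is not PI, since $\sigma$ has infinite order. Thus four is the only GK-dimension in which the statement of Theorem \ref{main} remains undecided.
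\end{example}

\end{document}
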